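\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}[1]{\mathbb{CP}^{#1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Deformation classes of mapping tori]{On the symplectic deformation class of a mapping torus of a projective hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gromov--Witten invariants do not determine the deformation class of a symplectic form, even when they are combined with the underlying topological data. For suitable hypersurfaces $X \subset \CP{n+1}$, we construct infinitely many symplectic forms on $X \times T^2$ which are cohomologous, homotopic as non-degenerate two-forms, and have the same Gromov--Witten invariants in all genera. No two of them are deformation equivalent, even up to diffeomorphism. The first part of the paper defines a deformation invariant, using compact Lagrangians in an infinite cyclic cover. We then estimate it from the Floer theory of a configuration of Lagrangian spheres in $X$, which is rigid for grading reasons. When $X$ is a cubic of even dimension at least four, the same construction gives infinitely many deformation classes with the same big quantum cohomology.
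\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper uses Lagrangian Floer theory to distinguish deformation classes of symplectic forms that Gromov--Witten theory cannot distinguish. The Floer-theoretic input is obtained by a grading argument resembling one in Sheridan's computation of the Fukaya category of a Fano hypersurface \cite{Sheridan}. One of the conclusions of that work is that Gromov--Witten invariants can be extracted from the Fukaya category. We show that the Floer theory of a hypersurface also yields deformation invariants of closed manifolds which go beyond Gromov--Witten invariants.

The main difficulty is that a Lagrangian need not survive a deformation of the symplectic form. We get around this by passing to a non-compact cover, on which the deformation becomes trivial.

The main results are stated in \S\ref{subsec:iresults}. The two ingredients of the proof are described in \S\ref{subsec:igrowth} and \S\ref{subsec:ifloer}.

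\subsection{Deformation classes and Gromov--Witten invariants}
\label{subsec:iresults}

Two symplectic forms on a closed manifold are \emph{deformation equivalent} if they are joined by a path of symplectic forms. The cohomology class may vary along the path. Deformation equivalent forms have homotopic almost-complex structures, and they have the same Gromov--Witten invariants.

Since the work of Ruan \cite{Ruan}, Gromov--Witten invariants have been the standard means of separating deformation classes in dimension at least six (see for example \cite{IP,HW}). It is a basic question whether anything more is needed: are two forms with homotopic almost-complex structures and equal Gromov--Witten invariants necessarily deformation equivalent, up to diffeomorphism? To our knowledge this question has been open. We answer it in the negative.

Let $X \subset \CP{n+1}$ be a smooth hypersurface of degree $d \ge 3$, with the Fubini--Study form $\omega$.

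\begin{definition}
\label{def:adm}
We call $X$ \emph{admissible} if $n \ge 4$ is even and
\begin{equation}
e := \gcd(n-1,d-3) > 1.
\end{equation}
\end{definition}

\begin{theorem}
\label{thm:main}
Suppose that $X$ is admissible and $d \ge 2n+2$. There are symplectic forms $\Omega_0,\Omega_1,\Omega_2,\ldots$ on $T^2 \times X$, where $\Omega_0$ is a product K\"ahler form, with the following properties.
\begin{enumerate}
\item The $\Omega_j$ are cohomologous, and homotopic through non-degenerate two-forms.
\item The $\Omega_j$ have the same Gromov--Witten invariants, in all genera and all homology classes.
\item If $i \neq j$, there is no diffeomorphism $f$ of $T^2 \times X$ such that $f^*\Omega_j$ is deformation equivalent to $\Omega_i$.
\end{enumerate}
\end{theorem}

The smallest example has $n=4$ and $d=12$, and has real dimension $10$. In the Fano range we prove:

\begin{theorem}
\label{thm:fano}
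Suppose that $X$ is admissible and $d \le n+1$; for example, $X$ is a cubic of even dimension $n \ge 4$. Then Theorem \ref{thm:main} holds with property \textup{(2)} restricted to genus zero.
\end{theorem}

The forms $\Omega_j$ are symplectic mapping tori of the powers of a single, smoothly trivial symplectomorphism of $X$.

\begin{remark}
The closest earlier work is Seidel's \cite{SeidelFlux}. He used Fukaya categories of symplectic mapping tori to construct closed manifolds which are not symplectomorphic although they are deformation equivalent. The idea of using a smoothly trivial symplectomorphism as monodromy is taken from there. Kartal \cite{Kartal} distinguished open mapping tori by their wrapped Fukaya categories. Ionel and Parker \cite{IP} computed the Gromov invariants of mapping tori in terms of Lefschetz numbers, and our genus-one calculation follows theirs. None of these results obstructs a deformation between closed manifolds with equal Gromov--Witten invariants.
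\end{remark}

\begin{remark}
Our examples have fundamental group $\Z^2$, and the proof depends on this. We do not settle the question for simply-connected manifolds, or in dimensions less than $10$. In Theorem \ref{thm:fano} we make no claim about higher genus.
\end{remark}

\subsection{A growth invariant}
\label{subsec:igrowth}

Let $\varphi$ be a symplectomorphism of $X$. Its mapping torus $(E_\varphi,\Omega_\varphi)$ is an $X$-bundle over $T^2$. One of its infinite cyclic covers is
\begin{equation}
Y := \R \times S^1 \times X,
\end{equation}
and the deck group of this cover is generated by a map isotopic to $\id \times \varphi$.

In \S\ref{sec:growth} we define a number $h(E_\varphi,\Omega) \in [0,\infty]$ for each symplectic form $\Omega$ on $E_\varphi$. It measures how fast deck transformations force compact Lagrangians in cyclic covers to intersect. Because $b_2(X) = 1$, a deformation of $\Omega$ becomes exact on such a cover after rescaling. Its primitives grow only linearly, so Moser's argument applies. This proves that $h$ is a deformation invariant. We also prove that
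\begin{equation}
\label{eqn:homog}
h(E_{\varphi^j},\Omega_{\varphi^j}) = j \cdot h(E_\varphi,\Omega_\varphi) < \infty \qquad \text{for all } j \ge 0.
\end{equation}
So it suffices to find one smoothly trivial $\varphi$ for which $h$ is positive.

\subsection{Lagrangian spheres in a hypersurface}
\label{subsec:ifloer}

The strategy of \cite{Sheridan} is to compute the Floer theory of a configuration of Lagrangian spheres in an exact piece of the hypersurface, and to regard the Floer theory of the closed hypersurface as a deformation of it. A grading finer than $\Z/2$ then leaves no room for unknown corrections.

In \S\ref{sec:floer} we apply a similar but simpler grading argument to the iterates of a product of Dehn twists. In a neighbourhood of an $A_3$ chain of spheres, we find Floer groups whose ranks grow exponentially and which are concentrated in a single degree modulo $n-1$. Every correction coming from the closed hypersurface has degree $1$ modulo $e$, so none of them can contribute. On the other hand $n-1$ is odd, so the generators cancel in the Euler characteristic. This is how $\varphi$ can be smoothly trivial and still have $h > 0$.

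For Fano hypersurfaces, the split-generation theorem of \cite{Sheridan} relates $h$ to the Fukaya category as a whole:

\begin{proposition}
\label{prop:cat}
Suppose that $n \ge 3$ and $3 \le d \le n+1$. Let $\cF(X)_w$ be the component of the monotone Fukaya category associated to the big eigenvalue, in the terminology of \cite{Sheridan}. For every symplectomorphism $\varphi$ of $X$, and all objects $A,B$ of $D^\pi \cF(X)_w$,
\begin{equation}
\limsup_{k \to \infty} \frac{1}{k} \log^+ \dim \mathrm{Hom}^*(A,\varphi^k B) \le h(E_\varphi,\Omega_\varphi).
\end{equation}
In particular, if $\varphi$ acts on this category with exponential growth, then $E_\varphi$ is not deformation equivalent to the product.
\end{proposition}

Here $\log^+ t := \log \max(1,t)$.

\begin{remark}
Growth rates of this kind go back to \cite{KS,DHKK}, and they are compared with volume growth in \cite{CGG,BCJKL}. Our symplectomorphism is modelled on Penner's construction \cite{Penner}, whose categorical version is studied in \cite{BK,BCJKL}. The new points are the deformation invariance of $h$, and its combination with the grading argument in the closed hypersurface.
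\end{remark}

\subsection{Organization of the paper}

In \S\ref{sec:growth} we construct the invariant $h$. In \S\ref{sec:floer} we make the Floer-theoretic computations and prove Proposition \ref{prop:cat}. In \S\ref{sec:smooth} we identify our mapping tori with $T^2 \times X$. In \S\ref{sec:gw} we compute their Gromov--Witten invariants, and prove Theorems \ref{thm:main} and \ref{thm:fano}.

\section{The growth invariant}
\label{sec:growth}

\subsection{Growth of intersection numbers}

Let $Y$ be a symplectic manifold, not necessarily compact. An isotopy of $Y$ is a smooth path of diffeomorphisms, with no condition on its support. It is \emph{Hamiltonian} if it is generated by a time-dependent smooth function. The time-one maps of Hamiltonian isotopies starting at the identity form a normal subgroup $\mathrm{Ham}(Y)$ of the symplectomorphism group.

For closed Lagrangians $K,K' \subset Y$, we set
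\begin{equation}
i(K,K') := \min \{ \#(K \cap gK') : g \in \mathrm{Ham}(Y),\ K \pitchfork gK' \}.
\end{equation}
This is symmetric in $K$ and $K'$. Since $K'$ is compact, we can cut off the Hamiltonian, so it is enough to consider compactly supported isotopies.

\begin{definition}
For a symplectomorphism $\Phi$ of $Y$, we define
\begin{equation}
h(\Phi) := \sup_{K,K'} \, \limsup_{k \to \infty} \frac{1}{k} \log^+ i(K,\Phi^k K'),
\end{equation}
where $K,K'$ range over all closed Lagrangians. We define $h[\Phi]$ to be the supremum of $h(\Phi')$ over all $\Phi'$ that are symplectically isotopic to $\Phi$.
\end{definition}

Both numbers are unchanged if we conjugate by a symplectomorphism, or multiply the symplectic form by a positive constant.

\begin{lemma}
\label{lem:basic}
The following hold.
\begin{enumerate}
\item If $g \in \mathrm{Ham}(Y)$, then $h(g\Phi) = h(\Phi)$.
\item If $j \neq 0$, then $h(\Phi^j) = |j| \, h(\Phi)$ and $h[\Phi^j] \ge |j| \, h[\Phi]$. In particular $h[\Phi^{-1}] = h[\Phi]$.
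\item If $\Phi$ is Lipschitz for some Riemannian metric on $Y$, then $h(\Phi) < \infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), normality gives $(g\Phi)^k = g_k \Phi^k$ with $g_k \in \mathrm{Ham}(Y)$.

For (2), we have $i(K,\Phi^{-k}K') = i(K',\Phi^k K)$, so we may assume $j>0$. Clearly $h(\Phi^j) \le j \, h(\Phi)$. The upper limit defining $h(\Phi)$ is attained along some progression $k = jq+c$, and
\begin{equation}
i(K,\Phi^{jq+c}K') = i(K,(\Phi^j)^q \, \Phi^c K').
\end{equation}
This gives the opposite inequality. The statement about $h[\Phi^j]$ follows by taking $j$th powers of the maps isotopic to $\Phi$.

For (3), we use the Crofton argument of \cite{CGG}. Choose functions $f_1,\ldots,f_M$ on $K$ whose differentials span every cotangent space. For $t$ in a small closed ball $B \subset \R^M$, let $K_t$ be the graph of $\sum t_l \, df_l$ in a Weinstein neighbourhood of $K$. These Lagrangians are Hamiltonian isotopic to $K$, and the evaluation map $B \times K \to Y$ is a submersion.

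Let $Z \subset Y$ be a closed submanifold of half dimension. By the coarea formula, its preimage in $B \times K$ has volume at most $C \cdot \mathrm{vol}(Z)$, with $C$ independent of $Z$. Projecting the preimage to $B$ gives
\begin{equation}
\int_B \#(K_t \cap Z) \, dt \le C \cdot \mathrm{vol}(Z).
\end{equation}
By Sard's theorem, $K_t \pitchfork Z$ for almost all $t$. Hence $i(K,\Phi^k K')$ is bounded by a constant times $\mathrm{vol}(\Phi^k K')$. It follows that $h(\Phi) \le \frac{1}{2}\dim Y \cdot \log^+ \mathrm{Lip}(\Phi)$.
\end{proof}

\begin{definition}
Let $(E,\Omega)$ be a closed symplectic manifold with $\pi_1(E) \cong \Z^2$. For a primitive element $v \in \pi_1(E)$, let $E_v$ be the cover with fundamental group $\langle v \rangle$, and let $\Phi_v$ be a generator of its deck group. We define
\begin{equation}
h(E,\Omega) := \sup_v \, h[\Phi_v].
\end{equation}
\end{definition}

This depends only on the symplectomorphism type of $(E,\Omega)$.

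\subsection{Mapping tori}

For the rest of this section, $(X,\omega)$ is any closed, simply-connected symplectic $2n$-manifold with $b_2(X) = 1$, and $\varphi$ is a symplectomorphism of it. Fix $\epsilon > 0$. We equip $\R^2 \times X$, with coordinates $(\theta,s,x)$, with the form $\epsilon \, d\theta \wedge ds + \omega$. It is preserved by the commuting maps
\begin{equation}
\rho(\theta,s,x) := (\theta+1,s,\varphi(x)), \qquad \sigma(\theta,s,x) := (\theta,s+1,x).
\end{equation}
The quotient by $\langle \rho,\sigma \rangle \cong \Z^2$ is the \emph{mapping torus} $(E_\varphi,\Omega_\varphi)$. It fibres over $T^2$. The form $\omega$ descends to a closed two-form $\hat\omega$ on $E_\varphi$, and
\begin{equation}
\Omega_\varphi = \epsilon \, d\theta \wedge ds + \hat\omega.
\end{equation}
Different choices of $\epsilon$ give deformation equivalent forms. By the Serre spectral sequence, $H^2(E_\varphi;\R)$ has basis $[d\theta \wedge ds], [\hat\omega]$.

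Let $v = \rho^a \sigma^b$ be primitive. The function $r := as - b\theta$ descends to a proper function on the cover $E_v$. We choose a constant one-form $\alpha$ on $\R^2$ with $dr \wedge \alpha = d\theta \wedge ds$.

\begin{proposition}
\label{prop:def}
If $\Omega^t$, $t \in [0,1]$, is a path of symplectic forms on $E_\varphi$, then $h(E_\varphi,\Omega^0) = h(E_\varphi,\Omega^1)$.
\end{proposition}

\begin{proof}
We may assume that the path is smooth. Write
\begin{equation}
[\Omega^t] = p(t) [\hat\omega] + q(t) [d\theta \wedge ds].
\end{equation}
Since $[\Omega^t]^{n+1} \neq 0$ and $[d\theta \wedge ds]^2 = 0$, the function $p$ never vanishes. After multiplying $\Omega^t$ by the positive number $p(0)/p(t)$, we may assume that $p$ is constant. Then
\begin{equation}
\frac{d}{dt}\Omega^t = q'(t) \, d\theta \wedge ds + d\beta_t
\end{equation}
for a smooth family of one-forms $\beta_t$ on $E_\varphi$.

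Fix $v$, and pull everything back to $E_v$. There the right-hand side equals $d\gamma_t$, where
\begin{equation}
\gamma_t := q'(t) \, r \alpha + \beta_t.
\end{equation}
Define $V_t$ by $\iota_{V_t}\Omega^t = -\gamma_t$. In a metric pulled back from $E_\varphi$, the form $dr$ is bounded and $|V_t| \le C(1+|r|)$. By Gronwall's inequality, $r$ stays bounded along any trajectory of $V_t$, forwards or backwards. Since $r$ is proper, $V_t$ integrates to diffeomorphisms $g_t$ of $E_v$, and $g_t^*\Omega^t = \Omega^0$.

The deck transformation $\Phi_v$ preserves every $\Omega^t$. Hence $g_t^{-1} \Phi_v g_t$ is a path of symplectomorphisms of $(E_v,\Omega^0)$, starting at $\Phi_v$. Its endpoint is conjugate, by the symplectomorphism $g_1$, to the map $\Phi_v$ of $(E_v,\Omega^1)$. So $h[\Phi_v]$ is the same for $\Omega^0$ and $\Omega^1$.
\end{proof}

We now compute the invariant for $\Omega_\varphi$. Let $Y := \R \times S^1 \times X$, with the form $\epsilon \, d\theta \wedge ds + \omega$.

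\begin{proposition}
\label{prop:value}
We have $h(E_\varphi,\Omega_\varphi) = h(\id \times \varphi)$, where $\id \times \varphi$ acts on $Y$.
\end{proposition}

\begin{proof}
Fix $v = \rho^a\sigma^b$. Let $V$ be a constant vector field on $\R^2$ with $dr(V) = 1$. It generates a symplectic flow $T_c$ of $E_v$, which commutes with the deck group. The class of $\iota_V \Omega_\varphi$ has non-zero period on $v$, so it spans $H^1(E_v;\R)$.

Let $g_t$ be a symplectic isotopy starting at the identity. For a suitable function $c(t)$, the isotopy $T_{-c(t)} g_t$ is generated by exact forms. Therefore every map symplectically isotopic to $\Phi$ has the form $g T_c \Phi$ with $g \in \mathrm{Ham}(E_v)$. By Lemma \ref{lem:basic}(1),
\begin{equation}
h[\Phi] = \sup_{c \in \R} h(T_c\Phi).
\end{equation}

Suppose that $\Phi$ preserves $r$ and commutes with $T_c$. If $c \neq 0$, then $(T_c\Phi)^k$ adds $kc$ to $r$, so it eventually disjoins any two compact sets. Thus $h(T_c\Phi) = 0$ for $c \neq 0$, and $h[\Phi] = h(\Phi)$. In particular $h[\id] = 0$.

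If $a \neq 0$, then $\sigma$ acts on $E_v$ as $\Phi_v^{\pm a}$. It is also the time-one map of the symplectic vector field $\partial_s$. Lemma \ref{lem:basic}(2) gives $|a| \, h[\Phi_v] \le h[\id] = 0$.

If $a = 0$, then $E_v = Y$, and we may take $\Phi_v = \rho$. This is isotopic to $\id \times \varphi$ through translations in $\theta$. The latter map preserves $r$ and commutes with $T_c$, so $h[\Phi_v] = h(\id \times \varphi)$.
\end{proof}

\begin{corollary}
\label{cor:homog}
Equation \eqref{eqn:homog} holds.
\end{corollary}

\begin{proof}
The map $\id \times \varphi$ is Lipschitz for a product metric. Now combine Proposition \ref{prop:value} with parts (2) and (3) of Lemma \ref{lem:basic}.
\end{proof}

\section{Computations in the Floer theory of a hypersurface}
\label{sec:floer}

From now on, except in \S\ref{subsec:big}, $X$ is an admissible hypersurface with either $d \le n+1$ or $d \ge 2n+2$. By the Lefschetz hyperplane theorem, $X$ is simply-connected and $\pi_2(X) = H_2(X) = \Z\ell$, where $\ell$ has degree one. We have
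\begin{equation}
c_1(\ell) = n+2-d = (n-1)-(d-3).
\end{equation}
So the minimal Chern number $N := |n+2-d|$ is a non-zero multiple of $e$. Note that $e$ is odd, and hence $e \ge 3$.

\subsection{Floer cohomology}
\label{subsec:hf}

We work with coefficients in $\Z/2$. We need Floer cohomology for Lagrangian spheres $L \subset X$, and for the Lagrangians
\begin{equation}
\hat L := \{0\} \times S^1 \times L \subset Y.
\end{equation}
On $Y$ we use almost-complex structures that are products outside a compact set. The maximum principle for $\theta$ then confines holomorphic curves to a compact region.

On annuli with boundary on two such Lagrangians, the symplectic area is a fixed non-zero multiple of the Maslov index. Indeed, the projection to $X$ can be capped off to a sphere, and the projection to $\R \times S^1$ has zero area and zero index. So the index of a Floer trajectory between given generators determines its energy.

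If $d \le n+1$, our Lagrangians are monotone with minimal Maslov number $2N \ge 6$, and Floer cohomology is defined as in \cite{Oh93} and \cite[\S 2.3]{Sheridan}.

If $d \ge 2n+2$, then $N \ge n$. A non-constant holomorphic sphere has Chern number at most $-N$, and a non-constant holomorphic disc has Maslov index at most $-2N$. Simple spheres and discs in $Y$ therefore have virtual dimensions at most $2n-4-2N \le -4$ and $n-2-2N \le -6$ respectively, and the dimensions in $X$ are smaller. They do not occur in generic families of almost-complex structures with at most three parameters. Non-simple curves give rise to simple ones (see \cite{Lazzarini} for discs). So there is no bubbling, and Floer's original construction applies.

In both cases Floer cohomology is invariant under compactly supported Hamiltonian isotopies. Using a product perturbation and a product almost-complex structure, we get
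\begin{equation}
HF^*(\hat L,\hat L') \cong H^*(S^1) \otimes HF^*(L,L').
\end{equation}
Consequently
\begin{equation}
\label{eqn:lower}
i(\hat L,\hat L') \ge \dim HF^*(L,L').
\end{equation}

\subsection{The exact computation}

The polynomial
\begin{equation}
z_1^2 + \ldots + z_{n-1}^2 + z_n^2 + 2z_n z_{n+1}^2
\end{equation}
has degree $3 \le d$, and it has an $A_3$ singularity at the origin. Smoothing it shows that $X$ contains an $A_3$ chain of Lagrangian vanishing spheres $L_0,L_1,L_2$ (compare \cite[\S 6]{KS}). That is, $L_1$ meets each of $L_0$ and $L_2$ transversely in one point, and $L_0 \cap L_2 = \emptyset$.

Let $U \subset X$ be a plumbing neighbourhood of the chain. It is a Liouville domain, homotopy equivalent to a wedge of three $n$-spheres. Let $\tau_1,\tau_2$ be the Dehn twists in $L_1,L_2$, supported in the interior of $U$. For $m \ge 1$, we define
\begin{equation}
\label{eqn:phi}
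\varphi_m := \tau_1^m \tau_2^{-m}.
\end{equation}

Since $c_1(U) = 0$, the exact Fukaya category $\cF(U)$ is $\Z$-graded. We write $HF^*_U$ for its morphism groups. The Dehn twists act by exact autoequivalences of $D^b\cF(U)$. By \cite[Corollary 17.17]{SeidelBook}, there are exact triangles
\begin{equation}
\label{eqn:triangle}
HF^*_U(L_j,L) \otimes L_j \to L \to \tau_j L,
\end{equation}
and $\tau_j L_j \cong L_j[1-n]$.

\begin{lemma}
\label{lem:exact}
For all $k \ge 0$, the group $HF^*_U(L_0,\varphi_m^k L_1)$ is concentrated in a single degree modulo $n-1$, and has dimension at least $(1+m^2)^k$.
\end{lemma}

\begin{proof}
Choose gradings so that $HF^*_U(L_1,L_2)$ lies in degree $1$. Then $HF^*_U(L_2,L_1)$ lies in degree $n-1$.

Say that an object of $D^b\cF(U)$ has \emph{type} $(a,b)$ if it is an iterated extension, in some order, of $a$ shifts of $L_1$ and $b$ shifts of $L_2$, where all shifts are by multiples of $n-1$. The objects $\tau_1 L_1$ and $\tau_2^{-1}L_2$ have types $(1,0)$ and $(0,1)$.

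From \eqref{eqn:triangle} we obtain exact triangles
\begin{equation}
L_1[-1] \to L_2 \to \tau_1 L_2, \qquad L_2[1-n] \to L_1 \to \tau_2 L_1.
\end{equation}
Rotating the first, and applying $\tau_2^{-1}$ to the second, gives exact triangles
\begin{equation}
L_2 \to \tau_1 L_2 \to L_1, \qquad L_2 \to \tau_2^{-1}L_1 \to L_1.
\end{equation}
So $\tau_1 L_2$ and $\tau_2^{-1}L_1$ both have type $(1,1)$.

Exact functors preserve extensions. Hence $\tau_1$ takes objects of type $(a,b)$ to objects of type $(a+b,b)$, and $\tau_2^{-1}$ takes them to objects of type $(a,a+b)$. Thus $\varphi_m$ acts on types by the matrix
\begin{equation}
\begin{pmatrix} 1 & m \\ 0 & 1 \end{pmatrix}
\begin{pmatrix} 1 & 0 \\ m & 1 \end{pmatrix}
=
\begin{pmatrix} 1+m^2 & m \\ m & 1 \end{pmatrix}.
\end{equation}
It follows that $\varphi_m^k L_1$ has type $(a_k,b_k)$ with $a_k \ge (1+m^2)^k$.

Now $HF^*_U(L_0,L_1)$ is one-dimensional, say in degree $c$, and $HF^*_U(L_0,L_2) = 0$. We claim that if $A$ has type $(a,b)$, then $\mathrm{Hom}^*(L_0,A)$ has dimension $a$ and lies in degrees congruent to $c$ modulo $n-1$. This follows by induction on $a+b$ from the long exact sequences of the extensions. The connecting maps vanish, because they have degree $1$ and $n-1 > 1$.
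\end{proof}

\subsection{Passing to the closed hypersurface}

The next lemma is the grading argument described in \S\ref{subsec:ifloer}. It is close in spirit to Oh's spectral sequence \cite{Oh96}.

\begin{lemma}
\label{lem:rigid}
Let $L,L'$ be Lagrangian spheres in the interior of $U$. If $HF^*_U(L,L')$ is concentrated in a single degree modulo $e$, then
\begin{equation}
\dim HF^*(L,L') = \dim HF^*_U(L,L').
\end{equation}
\end{lemma}

\begin{proof}
Make $L$ and $L'$ transverse inside $U$. Let $\lambda$ be the Liouville form, and use almost-complex structures that are of contact type near $\partial U$. The Floer complexes in $X$ and in $U$ have the same underlying vector space $C$, which we equip with the $\Z$-grading coming from $U$.

Let $u$ be a holomorphic strip in $X$. Gluing it to a smooth strip in $U$ with the same ends gives a class $j\ell \in \pi_2(X)$. This class is well-defined because $U$, $L$ and $L'$ are $2$-connected. We split the differential accordingly as $\partial = \sum_j \partial_j$. By the index formula,
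\begin{equation}
\label{eqn:degree}
\deg \partial_j = 1 - 2j \, c_1(\ell).
\end{equation}

If $u$ stays in $U$, then $j=0$. Suppose instead that $u$ leaves $U$. After moving $\partial U$ slightly, we may assume that it is transverse to $u$. Let $\Sigma$ be the part of the domain that maps outside the interior of $U$. Then
\begin{equation}
0 < \int_\Sigma u^*\omega = j \, \omega(\ell) + \int_{\partial\Sigma} u^*\lambda \le j \, \omega(\ell),
\end{equation}
where the last inequality comes from the contact type condition, as in \cite[Lemma 7.2]{AS}. Therefore $\partial_j = 0$ for $j<0$, and $\partial_0$ is the Floer differential in $U$.

Choose a contraction of $(C,\partial_0)$ onto its cohomology, with homotopy $\eta$ of degree $-1$. By \eqref{eqn:degree}, all components of $\eta \circ (\partial - \partial_0)$ have non-zero degrees of the same sign. Since $C$ is finite-dimensional, this operator is nilpotent. The homological perturbation lemma now produces a differential on $HF^*_U(L,L')$ whose cohomology is $HF^*(L,L')$. All of its components have degree $1$ modulo $2N$, and hence modulo $e$. As $e>1$, the hypothesis forces it to vanish.
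\end{proof}

\begin{corollary}
\label{cor:positive}
For every $m \ge 1$, we have $h(E_{\varphi_m},\Omega_{\varphi_m}) \ge \log(1+m^2) > 0$.
\end{corollary}

\begin{proof}
Since $e$ divides $n-1$, Lemmas \ref{lem:exact} and \ref{lem:rigid} show that $HF^*(L_0,\varphi_m^k L_1)$ has dimension at least $(1+m^2)^k$. By \eqref{eqn:lower},
\begin{equation}
i\big(\hat L_0, (\id \times \varphi_m)^k \hat L_1\big) \ge (1+m^2)^k.
\end{equation}
Now apply Proposition \ref{prop:value}.
\end{proof}

\subsection{The big component of the Fukaya category}
\label{subsec:big}

\begin{proof}[Proof of Proposition \ref{prop:cat}]
Here we use coefficients in $\C$. It is proved in \cite[\S 7]{Sheridan} that $\cF(X)_w$ is split-generated by a finite collection of Lagrangian spheres $L_\gamma$. Dimensions of morphism spaces are subadditive under cones, and they do not increase on passing to direct summands. So there is a constant $C$, depending on $A$ and $B$ but not on $k$, such that
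\begin{equation}
\dim \mathrm{Hom}^*(A,\varphi^k B) \le C \sum_{\gamma,\gamma'} \dim HF^*(L_\gamma,\varphi^k L_{\gamma'}).
\end{equation}
The Lagrangians $\hat L_\gamma$ and $(\id \times \varphi)^k \hat L_{\gamma'}$ are monotone and spin, and they have the same count $w$ of Maslov index $2$ discs. So their Floer cohomology is defined over $\C$, and \eqref{eqn:lower} holds for them. The claim follows from Proposition \ref{prop:value}.
\end{proof}

\section{The smooth topology of the mapping tori}
\label{sec:smooth}

\subsection{Powers of Dehn twists}

\begin{definition}
A symplectomorphism $\varphi$ is \emph{formally trivial} if there is a smooth isotopy $\varphi_\theta$ from $\id$ to $\varphi$, such that the loop $\theta \mapsto \varphi_\theta^*\omega$ is contractible in the space of non-degenerate two-forms.
\end{definition}

Concatenating and reversing isotopies shows that the formally trivial symplectomorphisms form a group.

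\begin{lemma}
\label{lem:formal}
If $n \ge 4$ is even, there is an $m \ge 1$ such that the $m$th power of any Dehn twist in a Lagrangian $n$-sphere is formally trivial.
\end{lemma}

\begin{proof}
We work with the model twist $\tau$ on the disc cotangent bundle $D^*S^n$, relative to the boundary. The size of the disc bundle is irrelevant, by rescaling. For even $n$, the class of $\tau$ in the smooth mapping class group relative to the boundary has finite order; see \cite{KRW}. So some power $f$ of $\tau$ is joined to $\id$ by an isotopy $f_\theta$ supported in the interior.

Let $\cN$ be the space of non-degenerate two-forms on $D^*S^n$ that are standard near the boundary. The loop $f_\theta^*\omega$ defines a class $\xi \in \pi_1(\cN)$. Concatenating the isotopies $f^i f_\theta$ for $i = 0,\ldots,j-1$ gives an isotopy from $\id$ to $f^j$, whose loop represents $\xi^j$. It therefore suffices to prove that $\pi_1(\cN)$ is finite.

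The space $\cN$ is a space of sections of a bundle with fibre homotopy equivalent to $O(2n)/U(n)$. Up to homotopy, $D^*S^n$ is obtained from its boundary by attaching one $n$-cell and one $2n$-cell. So $\pi_1(\cN)$ is finite provided that $\pi_{n+1}$ and $\pi_{2n+1}$ of the fibre are finite. For odd $j$, consider the exact sequence
\begin{equation}
\pi_j(U(n)) \to \pi_j(SO(2n)) \to \pi_j(SO(2n)/U(n)) \to \pi_{j-1}(U(n)).
\end{equation}
The last group is finite, since $j-1$ is even. For $j = n+1$ we are in the stable range, where the first map has finite cokernel. For $j = 2n+1$ the second group is finite, because the rational homotopy of $SO(2n)$ lies in degree $2n-1$ and in degrees congruent to $3$ modulo $4$.
\end{proof}

\subsection{Trivializing the mapping torus}

Let $\varphi$ be formally trivial. We take the isotopy $\varphi_\theta$ to be constant near $\theta = 0,1$, and extend it to all $\theta \in \R$ by the rule $\varphi_{\theta+1} = \varphi \circ \varphi_\theta$. Then $(\theta,s,x) \mapsto (\theta,s,\varphi_\theta(x))$ induces a fibre-preserving diffeomorphism
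\begin{equation}
G_\varphi: T^2 \times X \to E_\varphi.
\end{equation}

\begin{proposition}
\label{prop:smooth}
The form $G_\varphi^*\Omega_\varphi$ is cohomologous to the product form $\epsilon \, d\theta \wedge ds + \omega$, and homotopic to it through non-degenerate two-forms.
\end{proposition}

\begin{proof}
The form $G_\varphi^*\Omega_\varphi$ has the shape
\begin{equation}
\label{eqn:shape}
\epsilon \, d\theta \wedge ds + \eta_\theta + d\theta \wedge \beta_\theta,
\end{equation}
where $\eta_\theta = \varphi_\theta^*\omega$ and the $\beta_\theta$ are one-forms on $X$. It restricts to $\omega$ on the fibre over $(0,0)$, and has period $\epsilon$ on $T^2 \times \{x\}$. This determines its cohomology class.

The top power of any form of the shape \eqref{eqn:shape} is $(n+1)\epsilon \, d\theta \wedge ds \wedge \eta_\theta^n$. So such a form is non-degenerate whenever all $\eta_\theta$ are. We may therefore scale $\beta_\theta$ to zero, and then contract the loop $\eta_\theta$.
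\end{proof}

\section{Gromov--Witten invariants of the mapping tori}
\label{sec:gw}

By the Gromov--Witten invariants of a closed symplectic manifold $E$, we mean the classes
\begin{equation}
GW_{g,k,A} \in H_*(\Mbar_{g,k} \times E^k;\Q), \qquad A \in H_2(E),\quad 2g-2+k > 0,
\end{equation}
constructed for example in \cite{FO,LT}. We use the following standard properties.
\begin{itemize}
\item They are invariant under deformation.
\item For $A = 0$, they depend only on the homotopy class of the almost-complex structure.
\item For $A \neq 0$, they vanish if the moduli space of unpointed stable maps is empty or has negative virtual dimension.
\item They are given by the fundamental class of the moduli space when it is regular.
\end{itemize}

In this section $\varphi$ is a formally trivial symplectomorphism of $X$, and we identify $E_\varphi$ with $T^2 \times X$ by $G_\varphi$. We write homology classes as $A = p\ell + qT$, where $T = [T^2 \times \{x\}]$. By Proposition \ref{prop:smooth} and its proof,
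\begin{equation}
\hat\omega(A) = p\,\omega(\ell), \qquad \Omega_\varphi(A) = p\,\omega(\ell) + \epsilon q, \qquad c_1(A) = p\,c_1(\ell).
\end{equation}
The invariants with $A = 0$ agree with those of the product, by the same proposition.

We use \emph{split} almost-complex structures. These are the direct sum of the standard complex structure on $\R^2$ and a family $J_\theta$ of compatible structures on $X$, with $J_{\theta+1} = \varphi_*J_\theta$. The projection to $T^2$ is holomorphic for them.

\subsection{Genus zero}

\begin{proposition}
\label{prop:g0}
If $d \le n+1$, the genus-zero invariants of $E_\varphi$ agree with those of the product.
\end{proposition}

\begin{proof}
Here $E_\varphi$ is spherically monotone, so the invariants are represented by pseudocycles. For a split almost-complex structure, every genus-zero stable map lies in a fibre. The moduli space is the product of the $s$-circle with the parametrized moduli space of the family $J_\theta$, and it is regular whenever the latter is.

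Let $P$ be the bundle over the $\theta$-circle with fibre $F := \Mbar_{0,k} \times X^k$, whose monodromy is $\varphi$ on each copy of $X$. Then $GW_{0,k,A}$ is the image of $[S^1] \times Z$, where $Z \in H_*(P;\Q)$ is the class of the parametrized moduli space. This class has odd degree, and its intersection with a fibre is the corresponding invariant of $X$.

Since $n$ is even, $X$ has no odd homology, and neither does $\Mbar_{0,k}$. Hence $H_{odd}(F;\Q) = 0$. By the Wang sequence, an odd class on $P$ is determined by its intersection with a fibre. Under the trivialization of $P$ induced by $G_\varphi$, the class $Z$ is therefore the product of the $\theta$-circle with the invariant of $X$. The same holds when $\varphi = \id$.
\end{proof}

\subsection{All genera}

\begin{proposition}
\label{prop:allg}
If $d \ge 2n+2$, all Gromov--Witten invariants of $E_\varphi$ agree with those of the product.
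\end{proposition}

\begin{proof}
Let $A = p\ell + qT \neq 0$. The moduli space of unpointed stable maps of genus $g$ has complex virtual dimension
\begin{equation}
(n-2)(1-g) - Np.
\end{equation}
If $p>0$, this is negative, because $N \ge n$. If $p<0$, we deform $\epsilon$ to a value so small that $A$ has negative area. In both cases the invariants vanish.

Suppose that $p=0$. If $q<0$, the area is negative. If $g \ge 2$, the virtual dimension is negative. If $g=0$, the moduli space is empty, since $A$ is not spherical. It remains to treat $g=1$ and $A = qT$ with $q>0$. We follow \cite{IP}.

Changing $\varphi$ by a Hamiltonian isotopy changes $\Omega_\varphi$, up to a fibre-preserving diffeomorphism, by adding a form $d\theta \wedge dH$. The linear path between the two forms is symplectic, by the computation following \eqref{eqn:shape}. We may thus assume that the fixed points of $\varphi,\varphi^2,\ldots,\varphi^q$ are non-degenerate.

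Use a split almost-complex structure. The form $\hat\omega$ is non-negative on complex lines, and it vanishes only on the lines tangent to $\R^2$. Since $\hat\omega(A) = 0$, every stable map in class $A$ is tangent to $\R^2$. Its rational components are constant. So an unpointed stable map of genus one has smooth domain, and its projection to $T^2$ is a covering $\R^2/\Lambda \to T^2$, where $\Lambda \subset \Z^2$ has index $q$.

Let $a\Z$ be the image of $\Lambda$ under the $\theta$-projection, where $1 \le a \le q$. The lifts of the covering that are tangent to $\R^2$ correspond to the fixed points $x$ of $\varphi^a$. The part of the moduli space associated to $\Lambda$ is the orbifold quotient of this finite set by the deck group $\Z^2/\Lambda$.

These curves are regular. The covering itself is a regular map to $T^2$. The vertical part of the linearized operator has index zero. Its kernel consists of maps $\zeta: \R^2 \to T_xX$, equivariant for the holonomy, that satisfy
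\begin{equation}
\partial_\theta \zeta + J_\theta \, \partial_s \zeta = 0.
\end{equation}
The holonomy is linear and symplectic, so it preserves the standard primitive of the linear form $\omega_x$. By Stokes' theorem,
\begin{equation}
\int_{\R^2/\Lambda} |\partial_s \zeta|^2 = \int_{\R^2/\Lambda} \zeta^*\omega_x = 0.
\end{equation}
So $\zeta$ is constant. It is then fixed by $d\varphi^a(x)$, and hence zero.

The vertical operator commutes with translation in $s$. Its non-zero Fourier modes are complex-linear, so they contribute $+1$ to the sign of the curve. Its invariant mode is an ordinary differential operator with monodromy $d\varphi^a(x)$. The sign of the curve is therefore that of $\det(1-d\varphi^a(x))$, as in \cite{IP}. Since $\varphi$ is homotopic to the identity, the Lefschetz formula shows that the curves associated to $\Lambda$ have total weight $\chi(X)/q$.

Finally, consider the contribution of one such curve $u: \R^2/\Lambda \to E_\varphi$ to $GW_{1,k,A}$. It is the image of the compactified configuration space of $k$ points on $\R^2/\Lambda$, multiplied by the weight of $u$. By the K\"unneth formula, the class of this image depends only on the domain and on the map that $u$ induces on homology. Both are determined by $\Lambda$ and $A$. Hence $GW_{1,k,A}$ does not depend on $\varphi$.
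\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:fano}]
Choose $m$ as in Lemma \ref{lem:formal}, and let $\varphi := \varphi_m = \tau_1^m\tau_2^{-m}$. All powers of $\varphi$ are formally trivial. For $j \ge 0$, define
\begin{equation}
\Omega_j := G_{\varphi^j}^* \, \Omega_{\varphi^j},
\end{equation}
using the constant isotopy when $j=0$. Then $\Omega_0$ is the product form.

Property (1) is Proposition \ref{prop:smooth}. Property (2) is Proposition \ref{prop:allg} when $d \ge 2n+2$, and its genus-zero version is Proposition \ref{prop:g0} when $d \le n+1$.

Let $h_0 := h(E_\varphi,\Omega_\varphi)$. By Corollaries \ref{cor:homog} and \ref{cor:positive}, we have $0 < h_0 < \infty$ and
\begin{equation}
h(T^2 \times X,\Omega_j) = j \, h_0.
\end{equation}
Suppose that $f^*\Omega_j$ is deformation equivalent to $\Omega_i$ for some diffeomorphism $f$. Proposition \ref{prop:def}, together with the invariance of $h$ under symplectomorphisms, gives $i \, h_0 = j \, h_0$. Hence $i=j$, which proves (3).
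\end{proof}

\end{document}
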